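# The Steinitz constant of $\ell_p^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Steinitz constant of $\ell_p^d$ is $\Theta_p(\sqrt d)$ for every $2<p<\infty$. The best previous upper bound was $O(d^{1-1/p})$. For $\ell_\infty^d$ we improve the upper bound from $d$ to $O(\sqrt{d\log d})$, which proves the conjectured exponent $1/2$. Both results follow from a rearrangement theorem for smooth convex potentials.

## 1. Introduction

Let $X$ be a $d$-dimensional real normed space. Its *Steinitz constant* $\operatorname{St}(X)$ is the least number such that every finite zero-sum family in the unit ball can be ordered with all partial sums of norm at most $\operatorname{St}(X)$. The bound may not depend on the number $n$ of vectors.

**Previous results.**

- Grinberg and Sevastyanov [GS] proved $\operatorname{St}(X)\le d$ for every norm.
- The Euclidean case, $\operatorname{St}(\ell_2^d)=\Theta(\sqrt d)$, was settled in [OAI]. Comparing norms then gives the optimal order $d^{1/p}$ for $p\le2$, but only $O(d^{1-1/p})$ for $p>2$. The problem for $\ell_p$, $p\ge2$, is raised in [EW, §1.2].
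- For $\ell_\infty^d$ the conjectured order is $\sqrt d$ ([Bá], [BN, Problem 3]). To our knowledge no bound $o(d)$ was known.
- Better bounds are known when $n$ is limited. For example, Banaszczyk [Ban] gives $O(\sqrt{d\log(2dn)})$ in $\ell_\infty^d$. This gives no improvement on $d$ once $n\ge e^d$.

**New results.**

**Theorem 1.** There is an absolute constant $C$ such that, for all $d\ge1$ and $2\le p\le\infty$,
$$\sqrt{d/8}\ \le\ \operatorname{St}(\ell_p^d)\ \le\ C\sqrt{d\cdot\min\{p,\log 2d\}}.$$

The upper bound is new for $p>2$; the lower bound is classical. The order of growth of $\operatorname{St}(\ell_p^d)$ is thus determined for every finite $p$. For $p=\infty$ a gap of $\sqrt{\log d}$ remains, so we do not prove the full conjecture there.

Write $\Delta_hF(x)=F(x+h)+F(x-h)-2F(x)$. Call $F$ a *potential* if it is even and convex, vanishes at $0$, and tends to infinity at infinity.

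**Theorem 2.** Let $\Psi$ be a potential on a $d$-dimensional normed space $X$, with
$$\Delta_h\Psi(x)\le1+\|h\|^2\qquad(x,h\in X).$$
Then any $v_1,\dots,v_n$ in the unit ball with sum zero can be ordered so that every partial sum $s$ satisfies $\Psi(s/2)\le Cd$, where $C$ is absolute.

In particular, suppose $1<q\le2$ and $\|x+h\|^q+\|x-h\|^q\le2\|x\|^q+2\sigma^q\|h\|^q$. Taking $\Psi=\|\cdot\|^q/(2\sigma^q)$ gives
$$\operatorname{St}(X)\le C\sigma d^{1/q}.$$

*Proof of Theorem 1.* For $2\le p<\infty$, the space $\ell_p$ satisfies this inequality with $q=2$ and $\sigma^2=p-1$ [BCL]. If $p\ge\log2d$, the $\ell_p^d$ norm is within a factor $e$ of the norm with exponent $\max\{2,\log2d\}$. This gives the upper bound.

For the lower bound, take a Hadamard matrix of order $n=2^k$, where $n\le d+1<2n$, and delete its all-ones column. The rows sum to zero, and any $n/2$ of them have a sum of Euclidean norm $n/2$. In the normalized $L_p$ norm, the rows have norm $1$ and this sum has norm at least $\sqrt n/2$. ∎

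**Method.** Our signing step resembles the principle of Akbas and Sra [AS, §3.1], which builds on [GFL] and [SV]. To balance vectors in a non-Euclidean geometry, one takes a Gibbs density $e^{-U}$ adapted to that geometry and bounds the curvature of $U$ along the inputs. In [AS], the averaged curvature (the Fisher information) of a log-determinant barrier controls one signed sum. Lemma 4 below controls partial sums under a pointwise curvature bound. It gives Theorem 2 with $d+\log n$ in place of $d$.

The main work is to remove $\log n$. We cut the spectrum of the family into blocks. A block of dimension $D$ leads to ordering problems with only $e^{O(D)}$ vectors each, and costs $O(D)$. Reserved pools of vectors keep the path near a minimizer of the potential, so that these costs add.

## 2. Signing tools

The *deviations* of an ordered family $w_1,\dots,w_p$ are the vectors $\sum_{i\le t}w_i-\frac tp\sum_{i\le p}w_i$ for $0\le t\le p$. They are the partial sums of the centered family.

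We use two standard facts. Proofs are in [BN, Chapter 1].

**Lemma 3** ([Ch], [LSV]). Let $\Omega$ be a symmetric convex body.

(a) Suppose $\sum w_i=0$ and every ordering admits signs with all signed partial sums in $\Omega$. Then some ordering has all its partial sums in $\Omega$.

(b) Suppose every subfamily of the $w_i$ has a signed sum in $\Omega$. Then any reals $\xi_i$ can be rounded to $\xi_i'\in\{\lfloor\xi_i\rfloor,\lceil\xi_i\rceil\}$ with *error* $\sum(\xi'_i-\xi_i)w_i\in\Omega$.

The next proof couples three Metropolis walks. This device is due to Aden-Ali [AA]; see also [AT].

**Lemma 4.** Let $U$ be a potential with $\Delta_{w_i}U\le1$ everywhere for each $i$, and let $\mu$ be the probability measure with density proportional to $e^{-U}$. Let $\Omega$ be symmetric and convex, with $\mu(\Omega^c)<1/(3\tau+3)$. Given any $\tau$ indices $t$, there are signs such that $\sum_{i\le t}\varepsilon_iw_i\in6\Omega$ at all these indices.

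*Proof.* At step $i$, a walker at $x$ moves to $x\pm w_i$ with probability
$$p_\pm=\tfrac13\min\{1,e^{U(x)-U(x\pm w_i)}\},$$
and otherwise stays put. This step is reversible with respect to $\mu$.

We have $p_++p_-\ge1/3$. This is clear if one of the minima equals $1$. Otherwise $p_++p_-\ge\frac23e^{-1/2}$ by the curvature bound. So $(p_+,p_-)$ lies in the triangle with vertices $(\frac13,0)$, $(0,\frac13)$ and $(\frac13,\frac13)$.

Three such steps can be coupled so that their sum is always $\pm w_i$. By convexity it suffices to check this at the vertices. Suppose $c$ of the three walkers are two-sided, meaning at $(\frac13,\frac13)$. With probability $c/6$ let all three move, as follows.

- If $c=1$, the two-sided walker moves opposite to a fixed other walker.
- If $c=2$, the two-sided walkers move in directions $+$ and $-$.
- If $c=3$, use $(+,+,-)$ or $(-,-,+)$ with equal probability.

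The unused moving probabilities total $1-c/6$. Use them for moves of a single walker.

Start three walkers with law $\mu$, couple every step in this way, and let $\varepsilon_iw_i$ be the total step. Each walker always has law $\mu$. With positive probability all three lie in $\Omega$ at time $0$ and at the $\tau$ given times. A signed partial sum is the sum of their three displacements, so it then lies in $6\Omega$. ∎

For a potential $U$ on $\mathbb R^q$, the inequality $U(x/2)\le U(x)/2$ gives
$$\mathbb E_\mu e^{U/2}\le2^q.\tag{1}$$

**Corollary 5.** For $\Psi$ as in Theorem 2, any $p$ vectors in the unit ball can be ordered so that every deviation $e$ has $\Psi(e)\le C(d+\log p)$.

*Proof.* Apply Lemmas 4 and 3(a) to the centered vectors, with $U(x)=\Psi(6x)/145$ and $\Omega=\{U\le C(d+\log p)\}$. The measure condition follows from (1) and Markov's inequality. ∎

The following is a weak form of a theorem of Beck [Be], proved by his pigeonhole method.

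**Lemma 6.** Any finite family in $[-1,1]^R$ can be ordered so that the $r$-th coordinate of every deviation has absolute value at most $Cr^8$, for all $r$.

*Proof.* By centering and Lemma 3(a), it suffices to find signs with this bound for any given order. Put $s_q=2^{16\cdot2^q}$ for $q\ge0$. Read the vectors in order, each becoming an *item* of level $0$. An item of level $q$ will be a signed sum of at most $s_0\cdots s_{q-1}\le s_q$ of the vectors.

Whenever level $q$ holds $s_q$ items, consider their subset sums, which have coordinates in $[-s_q^2,s_q^2]$. Since $(2s_q^6)^{\sqrt{s_q}}<2^{s_q}$, two subset sums agree to within $s_q^{-4}$ in the first $\sqrt{s_q}$ coordinates. Remove the items in the symmetric difference of these subsets, and make the difference of the two sums an item of level $q+1$. Thus, for $q\ge1$, the first $s_q^{1/4}$ coordinates of a level-$q$ item have absolute value at most $s_q^{-2}$.

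At the end, give every surviving item the sign $+$. Items are only ever negated and merged, so the $t$-th signed partial sum is a signed sum of the items present at time $t$. Its $r$-th coordinate therefore has absolute value at most
$$s_0^2+\sum_{s_q<r^4}s_q^2+\sum_qs_q^{-1}\le Cr^8.\qquad∎$$

## 3. Coordinates and scales

Fix $X,\Psi,v_1,\dots,v_n$ as in Theorem 2. We may assume that the $v_i$ span $X$.

Put $Q=64$, and let $K$ be a sufficiently large absolute integer. From now on **$C$ denotes absolute constants independent of $K$**, while $C_K$ may depend on $K$.

### 3.1 A Dvoretzky–Rogers basis

Give $X$ the inner product for which $\sum_i\langle x,v_i\rangle v_i=x$. Successively choose $x_j$ to maximize $\langle x,x\rangle$ among vectors with $\|x\|\le1$ that are orthogonal to $x_1,\dots,x_{j-1}$. Put
$$\lambda_j=1/\langle x_j,x_j\rangle,\qquad f_j=\lambda_j\langle x_j,\cdot\rangle.$$
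Then $\|x_j\|=1$, the $f_j$ are the coordinate functionals, $\lambda_1\le\dots\le\lambda_d$, and
$$\sum_if_j(v_i)v_i=\lambda_jx_j,\qquad\sum_if_j(v_i)^2=\lambda_j.\tag{2}$$

Let $\pi_m$ be the coordinate projection onto $E_m=\operatorname{span}(x_{m+1},\dots,x_d)$. By maximality and Cauchy–Schwarz, $|f_l|\le\|\cdot\|$ on $E_{l-1}$. Hence $|f_l(x)|\le\|x\|+\sum_{j<l}|f_j(x)|$ for every $x$. By induction,
$$|f_l(x)|\le2^{l-m-1}\Big(\|x\|+\sum_{j\le m}|f_j(x)|\Big)\qquad(l>m).\tag{3}$$

Call $i$, or $v_i$, *$m$-light* if $|f_l(v_i)|\le Q^{l-m}$ for all $l\le m$. By (3), such a vector also satisfies
$$|f_l(v_i)|\le2^{l-m+1}\le Q^{l-m}\qquad(l>m).$$
Let $H_m$ be the set of indices that are not $m$-light. These sets increase with $m$, and (2) gives
$$|H_m|\le\sum_{l\le m}\lambda_lQ^{2(m-l)}.\tag{4}$$

### 3.2 Blocks

**Lemma 7.** There are integers $0\le m_0<\dots<m_L=d$ and powers $N_0,\dots,N_L$ of $K$ such that, with $D_k=m_{k+1}-m_k$:

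1. $\lambda_j\le N_kK^{j-m_k-1}$ for $j\le m_k$, and $\lambda_j\ge N_kK^{j-m_k}$ for $j>m_k$;
2. $N_0\ge K^d$ and $N_{k+1}\ge K^{D_k}N_k$;
3. $|H_{m_k}|\le2N_k/K$, $\ |H_{m_0}|\le K^{10d}$, and $|H_{m_{k+1}}|\le K^{10D_k}N_k$.

*Proof.* Put $a_0=d$, $a_j=\max\{d,\lfloor\log_K\lambda_j\rfloor\}$ and $b_j=a_j-3j$. Call $m\in\{0,\dots,d\}$ a *break* if $b_i\le b_j$ whenever $i\le m<j$. Let $m_0<\dots<m_L=d$ be the breaks. Put
$$\beta_k=\min_{j>m_k}b_j\quad(k<L),\qquad\beta_L=\max_jb_j,\qquad N_k=K^{\beta_k+3m_k+2}.$$
The $\beta_k$ are nondecreasing and at least $d$, which gives (2) of the lemma. We always have $\lambda_j<K^{a_j+1}$. For $j>m_0$ we have $a_j>d$, hence $\lambda_j\ge K^{a_j}$. This gives (1) of the lemma.

Each non-break lies in an interval $[i,j)$ with $a_j-a_i<3(j-i)$, and such an interval contains no break. A minimal subcover by these intervals covers each point at most twice. Since $a$ is nondecreasing,
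$$a_{m_0}\le7d,\qquad a_{m_{k+1}}-a_{m_k+1}\le6D_k.$$
The minimum defining $\beta_k$ is attained in $(m_k,m_{k+1}]$, so $\beta_k\ge a_{m_k+1}-3m_{k+1}$. It follows that $\lambda_j\le K^{8d}$ for $j\le m_0$, and $\lambda_{m_{k+1}}\le K^{9D_k}N_k$. The three bounds on heavy sets now follow from inequality (4) and the first assertion. ∎

### 3.3 Two auxiliary norms

Define
$$|x|_m^2=\sum_{l\le m}4^{m-l}f_l(x)^2+\sum_{l>m}Q^{-4(l-m)}f_l(x)^2,$$
$$\nu_m(x)^2=\min_{b\in E_m}\big(\|x-b\|^2+2|b|_m^2\big).$$
For $m'=m+D$ with $D\ge1$, the definitions give
$$\begin{gathered}\|x-\pi_mx\|\le\sqrt2\,|x-\pi_mx|_m,\qquad\nu_m(x)\le\min\{\|x\|,\sqrt2\,|x|_m\},\\2|x|_m\le|x|_{m'}\le Q^{2D}|x|_m,\qquad\nu_{m'}(x)\le2Q^{2D}\nu_m(x).\end{gathered}\tag{5}$$
An $m$-light vector has $|v_i|_m\le2$.

### 3.4 Ordering light vectors

Let $I$ be a set of $m$-light indices. Apply Lemma 6 with the normalized $f_l(v_i)$ and the indicators $\mathbf 1_{i\in H_s}$, $s>m$, as coordinates. List them by increasing distance of $l$ or $s$ from $m$. We obtain an *$m$-regular ordering* of $I$, which has two properties.

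- Every deviation $e$ satisfies $|f_l(e)|\le C2^{|l-m|}\max_{i\in I}|f_l(v_i)|$. In particular, $|e|_m\le C$.
- For $s>m$, every initial segment contains its proportional share of $I\cap H_s$, up to $C2^{s-m}$.

Cutting this ordering at the positions $\lfloor a|I|/M\rfloor$ gives an *$m$-regular splitting* into $M$ possibly empty groups. For an absolute constant $C_1$, it has the following properties.

- The sum of the first $a$ groups is within $C_1$ of $a/M$ times the total, in the norm $|\cdot|_m$.
- Each group contains at most $|I\cap H_s|/M+C_12^{s-m}$ indices of $H_s$, for $s>m$.

The next lemma is the form of Corollary 5 that charges only for one block.

**Lemma 8.** Let $m'=m+D$ with $D\ge1$, and let $\Lambda$ be a potential with
$$\Delta_h\Lambda\le C\big(1+\nu_{m'}(h)^2+|h|_m^2\big).$$
Consider any $p$ of the $m$-light vectors.

(a) They can be ordered so that every deviation $e$ has $\Lambda(e)\le C(D+\log p)$.

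(b) Any real coefficients on them can be rounded up or down with error $e$ satisfying $\Lambda(e)\le CD$.

*Proof.* Let $\Pi$ be the projection onto the coordinates $m<l\le m+4D$, and call the other coordinates *far*. Put
$$\gamma_l=2^{-|l-m|}Q^{m-l}f_l,\qquad\vartheta(x)^2=\sum_{l\text{ far}}4^{-|l-m|}\gamma_l(x)^2.$$
For $s>4D$ we have $Q^{-2(s-D)}\le(4Q)^{-s}$. Treat the far coordinates $l\le m$ and $l>m+4D$ separately, and use (5). For $y=x-\Pi x$ this gives
$$\nu_{m'}(y)+|y|_m\le C\vartheta(x),\qquad\text{so}\qquad\Lambda(12y)=\tfrac12\Delta_{12y}\Lambda(0)\le C(1+\vartheta(x)^2).$$

Let
$$U(x)=c\Big(\Lambda(12\Pi x)+\sum_{l\text{ far}}\gamma_l(x)^2\Big).$$
Each given vector $w$, centered or not, has $\|w\|\le2$ and $|f_l(w)|\le2Q^{l-m}$ for all $l$. Hence $\sum_l\gamma_l(w)^2$, $\nu_{m'}(\Pi w)$ and $|\Pi w|_m$ are at most $C$. So $\Delta_wU\le1$ for a small absolute $c>0$.

Under $\mu\propto e^{-U}$, the far $\gamma_l$ are independent Gaussians, independent of $\Pi x$. By (1),
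$$\mathbb E_\mu\exp\Big(\frac c2\big(\Lambda(12\Pi x)+\vartheta(x)^2\big)\Big)\le2^{4D}\prod_l\Big(1-\frac{4^{-|l-m|}}2\Big)^{-1/2}\le C2^{4D}.$$
Lemma 4 therefore applies to
$$\Omega=\{x:\Lambda(12\Pi x)+\vartheta(x)^2\le C(D+\log\tau)\}.$$
For $x\in\Omega$, convexity gives $\Lambda(6x)\le\frac12\Lambda(12\Pi x)+\frac12\Lambda(12y)\le C(D+\log\tau)$. Apply Lemma 3, with $\tau=p$ for (a) and $\tau=1$ for (b). ∎

## 4. Steering pools

For each $j>m_0$ we reserve a set of vectors whose signed sum points almost along $x_j$.

Let $m=m_k<j\le m_{k+1}$, $N=N_k$ and $s=j-m$. Put $\kappa_j=4^{-s-1}\lambda_j$ and
$$W_j=\{i:\ |f_l(v_i)|\le2^{-s}Q^{l-m}\text{ for every }l\text{ with }\lambda_l\le NQ^{8s}\}.$$
The indices in $W_j$ are $m$-light. By (2), the number of indices outside $W_j$ is at most
$$4^s(2N/K+NQ^{8s})\le NQ^{9s}.$$
Define $\rho(x)=\sum_l\lambda_l^{-1/4}|f_l(x)|$.

**Lemma 9.** There are disjoint sets $P_j\subseteq W_j$, $j>m_0$, and signs $\sigma_i$, such that the vectors $y_j=\kappa_j^{-1}\sum_{i\in P_j}\sigma_iv_i$ satisfy
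$$\rho(y_j-x_j)\le\tfrac12\rho(x_j).$$

*Proof.* Put $p_{ij}=4^{-s-1}|f_j(v_i)|\mathbf 1_{i\in W_j}$, where $s$ depends on $j$ as above.

We claim that $\sum_jp_{ij}\le1$. Let $m_k$ be the last break at which $i$ is light; if there is none, the sum is zero. The terms with $j\le m_k$ contribute at most $1/8$. The next block contributes at most $\sum_{s\ge1}4^{-s-1}2^{s+1}=1/2$. Later blocks contribute nothing.

Consider all nonnegative arrays supported on the pairs with $i\in W_j$, having row sums at most $1$, and giving the same vectors $\sum_ip_{ij}\operatorname{sgn}(f_j(v_i))v_i$. Here $\operatorname{sgn}0=1$. This set is a product of simplices cut by at most $d^2$ equations. At one of its vertices, at most $d^2$ rows are nonintegral. For that vertex, put $i$ in $P_j$ if the $(i,j)$ entry is $1$, and set $\sigma_i=\operatorname{sgn}f_j(v_i)$.

By (2), $\delta=y_j-x_j$ has the form $\sum_i\alpha_iv_i$, where $\alpha$ is supported on the indices outside $W_j$ and the nonintegral rows. Since $\lambda_j\ge K^{d+s}$,
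$$|\operatorname{supp}\alpha|\le2NQ^{9s},\qquad\|\alpha\|_2\le\lambda_j^{-1/2}+d/\kappa_j\le2\lambda_j^{-1/2}.$$
Cauchy–Schwarz gives
$$\|\delta\|\le Q^{5s}(N/\lambda_j)^{1/2},\qquad|f_l(\delta)|\le2(\lambda_l/\lambda_j)^{1/2}.$$
By (3), also $|f_l(\delta)|\le2^{l-m}Q^{5s}(N/\lambda_j)^{1/2}$ for $l>m$. Therefore
$$\frac{\rho(\delta)}{\rho(x_j)}\le2\sum_{l\le m}\Big(\frac{\lambda_l}{\lambda_j}\Big)^{1/4}+Q^{5s}\Big(\frac N{\lambda_j}\Big)^{1/4}\sum_{l>m}2^{l-m}\Big(\frac N{\lambda_l}\Big)^{1/4}.$$
By Lemma 7(1), this is at most $1/2$ for large $K$. ∎

We record two consequences. Fix $m=m_k$ and $N=N_k$ with $k<L$, and write $\pi=\pi_m$ and $[x]=N^{1/4}\rho(x)$.

**Steering.** The linear map $T:E_m\to X$ with $Tx_j=y_j-x_j$ has norm at most $1/2$ for the weighted $\ell_1$ norm $\rho$. So $I+\pi T$ is invertible on $E_m$, with inverse of norm at most $2$. Hence there are linear maps $c_j$ and $R$ on $E_m$ such that
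$$\sum_{j>m}c_j(b)y_j=b+R(b),\qquad\pi R(b)=0.$$
By Lemma 7(1), they satisfy
$$|c_j(b)|\le2(\lambda_j/N)^{1/4}[b],\qquad|R(b)|_m\le[b]\le K^{-1/8}|b|_m.\tag{6}$$

**Pool errors.** Let $m<j\le m_{k+1}$. Let $e$ be a deviation of an $m$-regular ordering of a subset of $P_j$, or the mean vector of that subset. Then
$$|e-\pi e|_m+[\pi e]\le C2^{m-j}.\tag{7}$$
For the coordinates $l\le m$, this follows from the definition of $W_j$. For $l>m$ and $i\in W_j$, use
$$(N/\lambda_l)^{1/4}|f_l(v_i)|\le2^{m-j}(QK^{-1/8})^{l-m}.$$
This holds by the definition of $W_j$ if $\lambda_l\le NQ^{8(j-m)}$. Otherwise it holds because $(N/\lambda_l)^{1/8}\le2^{m-j}$.

## 5. Proof of Theorem 2

### 5.1 Potentials and schedules

Define convex functions by $G_L=\Psi$ and
$$G_k(u)=\min_{z\in E_{m_k}}\big(G_{k+1}(u+z)+|z|_{m_k}^2\big).$$
Then $0\le G_k\le\Psi$, and
$$\Delta_hG_k\le1+\nu_{m_k}(h)^2.\tag{8}$$
To prove (8), let $z$ be the minimizer for $u$, and let $b\in E_{m_k}$. Test $G_k(u\pm h)$ with $z\mp b$. By downward induction, $\Delta_hG_k(u)\le1+\|h-b\|^2+2|b|_{m_k}^2$.

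A *schedule* is a family of nondecreasing right-continuous functions $F_i:\mathbb R\to\mathbb R$ with $F_i(t+1)=F_i(t)+1$. Its *path* $S(t)=\sum_iF_i(t)v_i$ is $1$-periodic.

At stage $k$ write $m=m_k$, $N=N_k$, $t_a=a/N$ and $P_{>m}=\bigcup_{j>m}P_j$. The intervals $[t_a,t_{a+1}]$ are *cells*. Put $B=3C_1+2$. We construct, for each $k$, a schedule with the following four properties.

**(I1)** Each index is of one of three kinds.

- *Placed:* $i\in H_m$. Here $F_i$ is integer-valued and jumps at a grid point. Different placed indices jump at different points.
- *Pooled:* $i\in P_j$ with $j>m$. Here $F_i(t)=t+\sigma_i\varphi_j(t)$, where $\varphi_j$ is periodic, affine on cells, and $2^{m-j-1}$-Lipschitz.
- *Assigned:* all other indices. Here $F_i$ is continuous, affine on cells, and integer at grid points. It therefore increases on exactly one cell per period, and we say that $i$ is assigned to that cell.

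**(I2)** For each $s>m$, at most $2|H_s\setminus P_{>m}|/N+B2^{s-m}$ indices of $H_s$ are assigned to any one cell.

**(I3)** For every $a$, $\ \nu_m\big(S(t_{a+1}^-)-S(t_a)\big)\le B$.

**(I4)** For every $t$ and every $r\in\ker\pi_m$,
$$G_k(S(t)+r)\le g_k+32|r|_m^2.$$

The numbers $g_k$ will satisfy $g_0\le C_Kd$ and $g_{k+1}\le g_k+C_KD_k$.

We use one elementary operation. Suppose an interval is divided into $M$ equal parts, and $p<M$ ordered vectors are given. To *place them evenly*, put the $q$-th at division point $\lfloor qM/(p+1)\rfloor$. These points are distinct and interior. At relative time $\theta$, the number placed is within $2$ of $\theta p$. So the placed sum, minus $\theta$ times the total, is a deviation plus the mean vector multiplied by a number in $[-2,2]$.

### 5.2 Stage 0

Take $\varphi_j=0$ and normalize $F_i(0)=0$. Order $H_{m_0}$ by Corollary 5 and place it evenly on the grid in $[0,1]$. This is possible by Lemma 7(3). Assign the remaining unpooled indices to the $N_0$ cells by an $m_0$-regular splitting. Then (I1) and (I2) hold.

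The unplaced vectors have total $-\sum_{i\in H_{m_0}}v_i$, of norm at most $N_0$. So the increment in (I3) has $\nu_{m_0}$-norm at most $1+2\sqrt2C_1\le B$.

Finally, $S(t)=\sum_i(F_i(t)-t)v_i=e+h$, where $\Psi(e)\le C_Kd$ and $\nu_{m_0}(h)\le C$. By (8) and $G_0\ge0$,
$$G_0(S(t)+r)\le2G_0(e)+1+\nu_{m_0}(h+r)^2\le C_Kd+4|r|_{m_0}^2.$$
This proves (I4).

### 5.3 From stage $k$ to stage $k+1$

Unprimed symbols $m,N,G,\pi,\nu,|\cdot|$ refer to stage $k$, and primed symbols to stage $k+1$. Put $D=m'-m$ and $M=N'/N\ge K^D$. All choices below are made on one period and extended periodically.

For $u\in X$ and $z\in E_m$, put
$$\Phi(u,z)=G'(u+z)+|z|^2,\qquad Y(u,z)=\Phi(u,z)-G(u)\ge0.$$
Take the second difference of $Y$ in a direction $(h,b)\in X\times E_m$. Using (8), the convexity of $G$, and $Y(u-h,z-b)\ge0$, we get
$$Y(u+h,z+b)\le2Y(u,z)+1+\nu'(h+b)^2+2|b|^2.\tag{9}$$

**Step 1: targets at the grid points.** Let $u_a=S(t_a)$, and let $z_a$ minimize $\Phi(u_a,\cdot)$. By (I1) and (I3), $\nu(u_{a+1}-u_a)\le B+1$. Let $b\in E_m$ attain the minimum defining this norm.

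By (9), $Y(u_{a+1},z_a-b)\le C$. Strong convexity gives $Y(u_{a+1},z)\ge|z-z_{a+1}|^2$ for all $z\in E_m$. Hence
$$|z_{a+1}-z_a|\le C.\tag{10}$$

Define the potential
$$\Lambda_a(e)=\Phi(u_a,z_a+2\pi e)+\Phi(u_a,z_a-2\pi e)-2G(u_a)+|e|^2.$$
By (5), $\nu'(\pi h)\le\nu'(h)+2|h|$. Together with (8), this shows that $\Lambda_a$ satisfies the hypothesis of Lemma 8. Also, by convexity,
$$|e|^2\le\Lambda_a(e),\qquad\Phi\big(u_a,z_a+\pi(e+e^*)\big)\le G(u_a)+\Lambda_a(e)+\Lambda_a(e^*).\tag{11}$$

**Step 2: steering, and assigning the pools of this block.** For $m<j\le m'$, split $P_j$ into $P_j^+$ and $P_j^-$ according to $\sigma_i$. Give each half an $m$-regular ordering. If $i$ is the $q$-th of the $p$ indices in its half, put
$$n_i(\tau)=\lfloor\tau-q/p\rfloor+1.$$
Let $\bar n_i(\tau)$ be the average of $n_i$ over $[\tau-\frac1{8N},\tau+\frac1{8N}]$. For $b\in E_m$, define
$$\tau_{j,a}^\pm(b)=t_a\pm\Big(\varphi_j(t_a)+\frac{c_j(b)}{\kappa_j}\Big),$$
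$$\mathcal E_a(b)=\sum_{m<j\le m'}\ \sum_\pm\ \sum_{i\in P_j^\pm}\Big(\bar n_i\big(\tau^\pm_{j,a}(b)\big)-\tau^\pm_{j,a}(b)\Big)v_i.$$

For each half and each real $\tau$, the sum $\sum_i(n_i(\tau)-\tau)v_i$ is a deviation plus the mean vector multiplied by a number in $[-1,1]$. Averaging, and summing (7) over $j$, gives
$$|\mathcal E_a(b)-\pi\mathcal E_a(b)|+[\pi\mathcal E_a(b)]\le C$$
uniformly in $b$. The map $\mathcal E_a$ is continuous. By Brouwer's theorem there is $b_a\in E_m$ with
$$b_a=z_a-\pi\mathcal E_a(b_a).$$
By (6) and (10), $[b_a]\le K^{-1/8}|z_a|+C$ and $[b_{a+1}-b_a]\le C$.

For every $j>m$, put $\varphi_j'(t_a)=\varphi_j(t_a)+c_j(b_a)/\kappa_j$ and interpolate affinely. Since $\kappa_j\ge4^{m-j-1}\lambda_j$, inequality (6) bounds the added slope by
$$C4^{j-m}(N/\lambda_j)^{3/4}\le2^{m-j-1}.$$
So $\varphi_j'$ is $2^{m-j}$-Lipschitz. For $j>m'$, replace $\varphi_j$ by $\varphi_j'$. It meets the Lipschitz requirement of stage $k+1$.

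For $m<j\le m'$, consecutive values of $\tau^\pm_{j,a}=\tau_{j,a}^\pm(b_a)$ increase by an amount in $[\frac1{2N},\frac3{2N}]$. For each $a$, round all the numbers $\bar n_i(\tau^\pm_{j,a})$ together, using Lemma 8(b) with $\Lambda_a$. The error $e_a$ satisfies
$$\Lambda_a(e_a)\le CD.$$
Each rounded value lies between $n_i(\tau^\pm_{j,a}-\frac1{8N})$ and $n_i(\tau^\pm_{j,a}+\frac1{8N})$, so these values are nondecreasing in $a$. Take them as the new $F_i(t_a)$ and interpolate affinely. The indices of these pools are now assigned.

Let $\tilde S$ be the resulting path. The difference $\tilde S-S$ is continuous and affine on cells. At $t_a$ it equals
$$\sum_{j>m}c_j(b_a)y_j+\mathcal E_a(b_a)+e_a=z_a+e_a+\omega_a,\tag{12}$$
where $\omega_a=R(b_a)+(I-\pi)\mathcal E_a(b_a)$. By (6),
$$\pi\omega_a=0,\qquad|\omega_a|\le K^{-1/8}|z_a|+C,\qquad|\omega_{a+1}-\omega_a|\le C.\tag{13}$$

For the indices of $P_j^\pm$ assigned to one cell, the functions $n_i$ all jump within one interval of length at most $2/N$. By regularity, at most $2|H_s\cap P_j^\pm|/N+C2^{s-m}$ of these indices lie in $H_s$. Together with (I2), each cell now has at most
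$$2|H_s\setminus P_{>m'}|/N+CD2^{s-m}\tag{14}$$
assigned indices from $H_s$, for every $s>m$.

**Step 3: refining the cells.** Let $p_a$ be the number of indices of $H_{m'}$ assigned to $[t_a,t_{a+1}]$. By (14) and Lemma 7(3), for large $K$,
$$p_a\le4M/K+CD2^D<M,\qquad p_a\le K^{11D}.$$
These indices are $m$-light. Order them by Lemma 8(a), using $\Lambda_a+\Lambda_{a+1}$. Every deviation $e^*$ then satisfies
$$\Lambda_a(e^*)+\Lambda_{a+1}(e^*)\le C_KD.\tag{15}$$
Divide the cell into $M$ subcells and place these indices evenly. The other indices assigned to the cell are $m'$-light. Assign them to the subcells by an $m'$-regular splitting.

Call the new path $S'$. Since $P_{>m'}$ is disjoint from $H_{m'}$, property (I1) holds at stage $k+1$. Property (I2) follows from (14), because $CD2^D/M+C_1\le B$.

For (I3), consider $\tilde S(t_{a+1}^-)-\tilde S(t_a)$. By the old (I3) and (10)–(13), its $\nu$-norm is at most $C\sqrt D$. By (5), its $\nu'$-norm is at most $CQ^{2D}\sqrt D\le M$. The sum of the newly placed vectors in the cell also has $\nu'$-norm at most $M$. The continuous increment of $S'$ over a subcell is $1/M$ times the difference of these two vectors, plus a splitting error. Its $\nu'$-norm is thus at most $2+2\sqrt2C_1\le B$.

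**Step 4: the bound (I4).** Let $t=t_a+\theta/N$ with $0\le\theta<1$. Write $\bar u=(1-\theta)u_a+\theta u_{a+1}$, and define $\bar z,\bar e,\bar\omega$ in the same way. Then $S(t)=\bar u-\theta J$, where $J$ is the jump of $S$ at $t_{a+1}$ and $\|J\|\le1$. By construction,
$$S'(t)=S(t)+\bar z+\bar e+\bar\omega+e^*+h.$$
Here $e^*$ satisfies (15). The vector $h$ consists of an $m'$-regular splitting error and a bounded multiple of a mean of $m$-light vectors. Hence
$$|h|+\nu'(h)\le C,\qquad|\bar e+e^*|\le C_K\sqrt D.$$

Put $z^\circ=\bar z+\pi(\bar e+e^*)$. The joint convexity of $\Phi$, with (11) and (15), gives
$$\Phi(\bar u,z^\circ)\le(1-\theta)G(u_a)+\theta G(u_{a+1})+C_KD.$$
The quantity $(1-\theta)G(u_a)+\theta G(u_{a+1})-G(\bar u)$ is nonnegative and concave in $\theta$. It is therefore at most twice its value at $\theta=1/2$, which is at most $C$ by (8). Thus
$$Y(\bar u,z^\circ)\le C_KD.\tag{16}$$

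Now let $r\in\ker\pi'$. Write $S'(t)+r=u+z$, where
$$z=z^\circ+\pi(h+r),\qquad u=S(t)+\bar\omega+(I-\pi)(\bar e+e^*+h+r).$$
We have $u-S(t)\in\ker\pi$ and $|r|\le|r|'/2$. So the old (I4) gives
$$G(u)\le g_k+C_KD+96|\bar\omega|^2+24(|r|')^2.$$

Next,
$$(u+z)-(\bar u+z^\circ)=-\theta J+\bar\omega+(I-\pi)(\bar e+e^*)+h+r.$$
By (5), this vector has $\nu'$-norm at most $C_K\sqrt D+2|\bar\omega|+\sqrt2|r|'$. Also $2|z-z^\circ|^2\le C+(|r|')^2$. Thus (9) and (16) give
$$Y(u,z)\le C_KD+12|\bar\omega|^2+7(|r|')^2.$$

Since $G'(u+z)=G(u)+Y(u,z)-|z|^2$, we obtain
$$G'(S'(t)+r)\le g_k+C_KD+31(|r|')^2+108|\bar\omega|^2-|z|^2.$$
Finally, (10) and (13) give
$$|\bar\omega|\le K^{-1/8}|\bar z|+C\le K^{-1/8}(|z|+|r|')+C_K\sqrt D.$$
For large $K$, it follows that $108|\bar\omega|^2\le|z|^2+(|r|')^2+C_KD$. This proves (I4) with $g_{k+1}=g_k+C_KD$, and completes the induction.

### 5.4 The ordering

All requirements on $K$ are absolute, so fix $K$ to meet them. At stage $L$ we have $m_L=d$ and $G_L=\Psi$, no index is pooled, and
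$$g_L\le C_K\Big(d+\sum_kD_k\Big)\le2C_Kd.$$

Go through the cells of one period from left to right. In each cell, list its assigned vectors in a $d$-regular ordering. Then list the vector placed at its right endpoint, if there is one. Every index appears exactly once.

Let $s$ be a partial sum of this ordering. Then $S(0)+s$ equals $S(t)+r$ or $S(t^-)+r$ for some $t$, with $|r|_d\le C$. Since $\ker\pi_d=X$, property (I4) and the continuity of $\Psi$ give
$$\Psi(S(0)+s)\le g_L+C.$$
The same bound holds for $\Psi(-S(0))=\Psi(S(0))$. By convexity, $\Psi(s/2)\le g_L+C=O(d)$. ∎
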